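\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Lob}{\mathbb{H}}
\newcommand{\RZ}{\mathcal{R}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem*{URC}{Property URC}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Realisation of cycles by hyperbolic manifolds: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaifullin proved that if the fundamental group of a closed hyperbolic $n$-manifold is commensurable with a uniform right-angular reflection group, then a non-zero multiple of every $n$-dimensional homology class of every space is realised by a finite-sheeted covering of this manifold. We give a short proof, which uses neither the permutahedron nor any metric estimate. It rests on two facts: left and right multiplications in a finite group commute, and a compact right-angular hyperbolic polytope has no empty $4$-circuit of facets. The argument also recovers Gaifullin's results on small covers. Combined with theorems of Charney--Davis, Haglund--Wise, and Wise, it shows that in every dimension $n\ge2$ each closed oriented manifold is dominated by a hyperbolic one, as conjectured by Kotschick and L\"oh.
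\end{abstract}

\maketitle

\section{Introduction}
\label{section_intro}

Throughout the paper $n\ge 2$, and the word \textit{manifold}, used without qualification, refers to a closed connected oriented manifold.

One says that $M^n$ \textit{dominates}~$N^n$ if some mapping $M^n\to N^n$ has non-zero degree. Carlson and Toledo~\cite{CaTo89} asked for a manageable class of $n$-dimensional manifolds whose members dominate all the others. Kotschick and L\"oh~\cite{KoLo09} proposed the following answer.

\begin{conj}[Kotschick--L\"oh]\label{conj_main}
Every manifold~$N^n$ is dominated by a hyperbolic manifold.
\end{conj}

For surfaces this is clear, and for $n=3$ it follows from work of Brooks~\cite{Bro85}. Ontaneda~\cite{Ont20} obtained dominating manifolds whose curvature is arbitrarily close to~$-1$. Gaifullin~\cite{Gai13} settled the case $n=4$ by studying manifolds~$M^n$ with the following property of \textit{universal realisation of cycles}, which he called \textit{URC-manifolds}.

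\begin{URC}
Whenever $X$ is a path-connected space and $z\in H_n(X,\Z)$, some finite-sheeted covering~$\hM^n$ of~$M^n$ admits a mapping $f:\hM^n\to X$ with $f_*[\hM^n]=kz$, where $k$ is a non-zero integer.
\end{URC}

For a general space~$X$, one applies this to each path component. Passing to a further covering of~$\hM^n$ only multiplies~$k$. Hence, if two manifolds have a common finite-sheeted covering and one of them is URC, then so is the other. Taking $X=N^n$, we see that a single hyperbolic URC-manifold proves Conjecture~\ref{conj_main} in its dimension.

The first URC-manifolds were glued of permutahedra~\cite{Gai08a},~\cite{Gai08b}. Hyperbolic examples come from discrete groups generated by reflections in the Lobachevsky space~$\Lob^n$. Such a group is \textit{right-angular} if its mirrors are pairwise orthogonal or disjoint, and \textit{uniform} if it has a compact fundamental domain. Our main purpose is a simpler proof of the following result.

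\begin{theorem}[{Gaifullin~\cite[Theorem~1.5]{Gai13}}]\label{theorem_hyp}
A hyperbolic manifold $\Lob^n/\Gamma$ is URC provided that $\Gamma$ is commensurable with a uniform right-angular reflection group $W\subset\Isom(\Lob^n)$.
\end{theorem}

The right-angular pentagon, dodecahedron, and $120$-cell supply such groups~$W$, and each of them has a torsion-free orientation-preserving subgroup of finite index.

\begin{cor}
Hyperbolic URC-manifolds exist, and Conjecture~\ref{conj_main} holds, for $n=2,3,4$.
\end{cor}

Later Sun~\cite{Sun15} showed, by methods special to dimension~$3$, that all hyperbolic $3$-manifolds are URC.

The proof in~\cite{Gai13} has two halves. In the first, copies of the permutahedron are placed over the simplices of a cycle and glued together by commuting involutions. These are extracted from a semi-direct product of a free product of groups~$\Z_2$ with a group of its automorphisms; for other versions of this construction, see \cite{Gai08b}, \cite{Gai12}, \cite{Gai16}. In the second half, one builds a right-angular polytope containing a large ball, shows that its facets look small from the centre, and approximates the radial projection by a combinatorial mapping onto the permutahedron.

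We keep Gaifullin's idea of gluing copies of one cell over a cycle, and we replace both halves. The involutions are constructed one at a time, each as a right multiplication in a finite group (Proposition~\ref{propos_inv}). This use of left and right multiplications is the device behind Neumann's permutational products~\cite{Neu60}. Instead of a large polytope we take the $2^n$ chambers around a single vertex. What we need to know about their union is a restatement of the ``no-$\square$-condition'' of Siebenmann and Gromov~\cite{Gro87}, so nothing has to be estimated or approximated. (Enlarging the chamber of a right-angular group is a classical step, going back to Scott~\cite{Sco78}.) Apart from elementary topology, we use only Poincar\'e's theorem on reflection groups and the fact that a uniform lattice in~$\Isom(\Lob^n)$ does not contain~$\Z^2$.

For $n\ge5$ there are no groups~$W$ as in Theorem~\ref{theorem_hyp}, see~\cite{Vin84}. Our argument, however, does not require the chamber to be a polytope. This leads to the following result, which for $n\ge 5$ is new as far as we know. Unlike Theorem~\ref{theorem_hyp}, it depends on three deep theorems quoted from the literature.

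\begin{theorem}\label{theorem_all}
Hyperbolic URC-manifolds exist, and Conjecture~\ref{conj_main} holds, for every $n\ge2$.
\end{theorem}

Section~\ref{section_glue} recalls how manifolds are glued of copies of a manifold with corners, and section~\ref{section_cond} states sufficient conditions for them to be URC. Sections~\ref{section_inv}--\ref{section_vertex} contain the whole proof of Theorem~\ref{theorem_hyp}. The last two sections are independent of each other and are not needed for it. In section~\ref{section_cells} we derive the remaining main results of~\cite{Gai13}, and in section~\ref{section_all} we prove Theorem~\ref{theorem_all}. Statements from~\cite{Gai13} are numbered as in the preprint of January 2012.

\section{Manifolds glued along facets}
\label{section_glue}

By a \textit{manifold with corners} we mean a compact connected oriented $n$-manifold~$Q$ with boundary, together with non-empty closed subsets $F_1,\ldots,F_m$, its \textit{facets}, subject to one condition. A point lying in exactly $k$ facets must have a neighbourhood $[0,\infty)^k\times\R^{n-k}$ that meets these facets in the sets $x_1=0,\ \ldots,\ x_k=0$ and misses the other facets. Simple polytopes are the basic examples.

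The right-angular Coxeter group of~$Q$ is
$$
W_Q=\langle s_1,\ldots,s_m\mid s_j^2=1,\ \ s_is_j=s_js_i\ \text{if}\ F_i\cap F_j\ne\emptyset\rangle.
$$
For $y\in Q$, let $W(y)\cong\Z_2^k$ be the subgroup generated by those~$s_j$ for which $y\in F_j$. Following~\cite{Vin71} and~\cite{DaJa91}, to a finite $W_Q$-set~$C$ we assign the space
$$
Q[C]=(Q\times C)/\sim,\qquad (y,c)\sim(y,gc)\ \text{ for }g\in W(y).
$$
We call $C$ \textit{admissible} if each group~$W(y)$ acts freely on it.

\begin{propos}\label{propos_cover}
Let $C$ be admissible. Then $Q[C]$ is a closed manifold, possibly disconnected or non-orientable. For each non-empty finite $W_Q$-set~$B$, the projection $Q[B\times C]\to Q[C]$ is a finite-sheeted covering.
\end{propos}

\begin{proof}
Take a neighbourhood $[0,\infty)^k\times\R^{n-k}$ of~$y$ as above. Its $2^k$ copies indexed by one $W(y)$-orbit in~$C$ fit together to form~$\R^n$. The same holds for the diagonal action on $B\times C$, and each $W(y)$-orbit in $B\times C$ projects bijectively onto an orbit in~$C$.
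\end{proof}

For instance, let $s_j$ act on~$\Z_2^m$ as the $j$th generator. The resulting manifold $\RZ_Q=Q[\Z_2^m]$ is connected and orientable.

An \textit{empty $4$-circuit} is a cyclic sequence of four distinct facets in which consecutive facets meet and opposite facets do not. Killing all the other generators retracts~$W_Q$ onto the group $(\Z_2*\Z_2)\times(\Z_2*\Z_2)$ defined by these four. Therefore,
\begin{equation}\label{eq_Z2}
\text{if $W_Q$ does not contain $\Z^2$, then $Q$ has no empty $4$-circuit.}
\end{equation}

\section{Sufficient conditions for the URC property}
\label{section_cond}

Two sets are \textit{nested} if one of them contains the other. A \textit{nested labelling} of~$Q$ assigns to each facet~$F_j$ a non-empty proper face~$\tau_j$ of the simplex~$\Delta^n$ so that $\tau_i$ and~$\tau_j$ are nested whenever $F_i\cap F_j\ne\emptyset$. The following criterion is a version of \cite[Theorem~3.2(a)]{Gai13} for manifolds with corners.

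\begin{theorem}\label{theorem_nested}
Suppose that $Q$ has a nested labelling and a mapping $\pi:(Q,\partial Q)\to(\Delta^n,\partial\Delta^n)$ of non-zero degree with $\pi(F_j)\subset\tau_j$ for all~$j$. Then each manifold~$Q[C]$ with $C$ admissible is URC.
\end{theorem}

Let $E_1,\ldots,E_n$ be distinct facets of a manifold with corners~$P$. A point of their intersection has a chart $[0,\infty)^n$ in which $E_i$ is given by $x_i=0$, and the orientation of this chart gives the point a sign. We say that $E_1,\ldots,E_n$ form a \textit{good corner} if
\begin{itemize}
\item[(i)] $E_1\cap\dots\cap E_n$ is non-empty and all its points have the same sign;
\item[(ii)] no other facet meets each of $E_1,\ldots,E_n$.
\end{itemize}
Until section~\ref{section_all}, the intersection in~(i) will be a single point in all our applications.

\begin{theorem}\label{theorem_corner}
If a manifold with corners~$P$ has a good corner and no empty $4$-circuit, then $\RZ_P$ is URC.
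\end{theorem}

The third statement concerns \textit{simple cells}. The simple cell~$P$ dual to a combinatorial $(n-1)$-sphere~$K$ with vertices $v_1,\ldots,v_m$ is the cone over~$K$. Its facet~$F_j$ is the star of~$v_j$ in the barycentric subdivision~$K'$. Every simple polytope is a simple cell. Put
$$
R=\sqrt{\frac{n(n+1)(n+2)}{12}},\qquad
\varepsilon_n=\arccos\left(1-\frac1{R^2}\right),\qquad
\rho_n=\log\left(\sqrt{2R^2}+\sqrt{2R^2-1}\right).
$$

\begin{theorem}\label{theorem_cells}
Let $P$ be the simple cell dual to~$K$. Each of the following conditions implies that $\RZ_P$ is URC:
\begin{itemize}
\item[(a)] some simplicial mapping $K\to(\partial\Delta^n)'$ has non-zero degree;
\item[(b)] $K=L'$ for a combinatorial sphere~$L$;
\item[(c)] some mapping $K\to\bS^{n-1}$ of non-zero degree takes each simplex to a set of diameter less than~$\varepsilon_n$;
\item[(d)] $P$ is a simple convex polytope in~$\Lob^n$ with a closed ball of radius~$\rho_n$ in its interior;
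\item[(e)] $K$ is a flag complex and $P$ has no empty $4$-circuit;
\item[(f)] $\RZ_P$ carries a locally $\mathrm{CAT}(-1)$ geodesic metric.
\end{itemize}
\end{theorem}

The conclusion passes to the small covers of~$P$, since $\RZ_P$ covers each of them. Parts (a)--(e) are \cite[Theorem~3.2]{Gai13}, and (a) includes the permutahedron, for which $K=(\partial\Delta^n)'$. Part~(f) is \cite[Theorem~3.3]{Gai13} with two hypotheses removed: the metric need not be $\Z_2^m$-invariant, and it need not be hyperbolic near any point.

\section{A construction of commuting involutions}
\label{section_inv}

Let $A$ be a non-empty finite set of mappings $\sigma:\Delta^n\to Z$ to some space~$Z$, each endowed with a sign. Two of them are \textit{opposite along} a face $\tau\subset\Delta^n$ if they agree on~$\tau$ and have different signs. We assume that
\begin{itemize}
\item[$(*)$] \textit{for each proper face~$\tau$, there is an involution~$r_\tau$ of~$A$ such that $\sigma$ and~$r_\tau\sigma$ are opposite along~$\tau$ for all $\sigma\in A$.}
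\end{itemize}
The involutions~$r_\tau$ need not commute. We now obtain commuting ones on a larger set.

\begin{propos}\label{propos_inv}
For each nested labelling $\tau_1,\ldots,\tau_m$ of~$Q$, there exist a non-empty finite $W_Q$-set~$B$ and a mapping $B\to A$, $b\mapsto\sigma_b$, such that $\sigma_b$ and~$\sigma_{s_jb}$ are opposite along~$\tau_j$ for all $b$ and~$j$.
\end{propos}

\begin{proof}
Number the facets so that $\dim\tau_1\ge\dots\ge\dim\tau_m$. We define the involutions~$s_j$ in this order. At every stage $B=A\times T$ for a finite set~$T$, and $\sigma_b$ is the first coordinate of~$b$. Initially $T$ is a point.

Suppose that $s_1,\ldots,s_{j-1}$ have been defined, have the required property, and commute whenever their facets meet. Let $G$ be the group of permutations of~$B$ that they generate. Replace $B$ by $B\times G$ with the diagonal action. This preserves our assumptions and makes the action of~$G$ free. The new involution has to commute with the subgroup
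$$
H=\langle s_i\mid i<j,\ F_i\cap F_j\ne\emptyset\rangle\subset G.
$$

If there are no such indices~$i$, put $s_j=r_{\tau_j}\times\mathrm{id}_T$. Otherwise, let $s$ be one of the listed generators of~$H$, choose a base point~$b$ in each $H$-orbit, and put
$$
s_j(hb)=hsb,\qquad h\in H.
$$
Each orbit is a copy of~$H$, on which $H$ acts by left multiplications and $s_j$ by right multiplication by~$s$. Hence $s_j$ is an involution commuting with~$H$. It reverses signs, because each generator of~$H$ does and the word~$hs$ is one letter longer than~$h$. Finally, $\tau_i\supset\tau_j$ for each generator~$s_i$ of~$H$. So the restriction of~$\sigma_b$ to~$\tau_j$ is constant along every $H$-orbit, and is therefore preserved by~$s_j$.
\end{proof}

\section{Proof of Theorem~\ref{theorem_nested}}
\label{section_nested}

Let $X$ be path-connected and let $z\in H_n(X,\Z)$ be non-zero; for $z=0$ a constant mapping will do. We first make the usual passage to a pseudo-manifold, cf.~\cite[Section~2.1]{Hat02}. Represent~$z$ by a sum of singular simplices with coefficients~$\pm1$, pair off the facets that cancel in its boundary, glue the simplices along paired facets, and subdivide. Then form the connected sum of the components at interior points of $n$-simplices, extending the mapping to~$X$ along paths. We obtain a finite simplicial complex~$Z$ and a mapping $Z\to X$ taking~$[Z]$ to~$z$. The complex~$Z$ is a union of coherently oriented $n$-simplices, each $(n-1)$-simplex lies in exactly two of them, and any two of them are joined by a chain of such neighbours. In particular, $H_n(Z,\Z)$ is infinite cyclic with generator~$[Z]$. Thus it is enough to map a finite-sheeted covering of~$Q[C]$ to~$Z$ with non-zero degree.

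Parametrise each $n$-simplex of the barycentric subdivision~$Z'$ by the affine mapping $\sigma:\Delta^n\to Z$ that takes the $i$th vertex to the barycentre of an $i$-simplex, $i=0,\ldots,n$. Let $A$ be the set of these mappings, and give~$\sigma$ the sign $+$ or~$-$ according as it preserves or reverses the orientation. For each facet of~$\Delta^n$, every $\sigma\in A$ is opposite along this facet to exactly one element of~$A$, namely, to its neighbour across the facet. Every proper face lies in a facet, so $(*)$ holds.

Take the set~$B$ given by Proposition~\ref{propos_inv}, and let $\hM$ be a component of $Q[B\times C]$. By Proposition~\ref{propos_cover}, it is a finite-sheeted covering of~$Q[C]$. Define
$$
f:\hM\to Z,\qquad f[y,b,c]=\sigma_b(\pi(y)).
$$
This is well defined: if $y\in F_j$, then $\pi(y)$ lies in~$\tau_j$, where $\sigma_b$ and~$\sigma_{s_jb}$ agree.

Orient the copy of~$Q$ indexed by $(b,c)$ by the sign of~$\sigma_b$. Copies glued along a facet receive different signs, so this orients~$\hM$. Each copy, relative to its boundary, is now mapped onto a simplex of~$Z'$ with the same degree $\deg\pi$. Hence $\deg f$ equals $\deg\pi$ times the number of copies lying over any given $n$-simplex of~$Z'$. Choosing a simplex over which some copy lies, we see that $\deg f\ne0$. \qed

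\section{Proofs of Theorems~\ref{theorem_corner} and~\ref{theorem_hyp}}
\label{section_vertex}

\begin{proof}[Proof of Theorem~\ref{theorem_corner}]
Let $E_1,\ldots,E_n$ be the good corner. For each of the remaining facets~$F$, put
$$
J(F)=\{i\mid F\cap E_i\ne\emptyset\}.
$$
By~(ii), this is a proper subset of $\{1,\ldots,n\}$. The key observation is that
\begin{equation}\label{eq_key}
J(F)\text{ and }J(F')\text{ are nested whenever }F\cap F'\ne\emptyset.
\end{equation}
Indeed, if $p\in J(F)\setminus J(F')$ and $q\in J(F')\setminus J(F)$, then $F,F',E_q,E_p$ is an empty $4$-circuit.

Glue $2^n$ copies of~$P$ around the corner, that is, put
$$
Q=\bigl(P\times\{\pm1\}^n\bigr)/\sim,\qquad (y,e)\sim(y,e')\ \text{ if }e_i=e_i'\text{ for all }i\text{ with }y\notin E_i.
$$
This is a manifold with corners. A facet of~$Q$ is specified by a facet $F\ne E_1,\ldots,E_n$ of~$P$ and by signs~$e_i$ for $i\notin J(F)$; it is the union of the copies of~$F$ with these signs. Facets of~$Q$ over the same~$F$ are disjoint. If $P$ has $m$ facets, then performing the remaining gluings in~$\RZ_P$ shows that $\RZ_P=Q[\Z_2^{m-n}]$, where each facet over~$F$ acts by the generator corresponding to~$F$. This $W_Q$-set is admissible. It remains to check the hypothesis of Theorem~\ref{theorem_nested} for~$Q$.

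Choose a metric on~$P$ in which disjoint facets are at distance at least~$1$, and define
$$
t:Q\to[-1,1]^n,\qquad t_i[y,e]=e_i\min\bigl(1,\dist(y,E_i)\bigr).
$$
The mapping~$t$ takes a facet over~$F$ into the proper face of the cube given by $t_i=e_i$, $i\notin J(F)$. The two faces obtained from intersecting facets of~$Q$ have a common point, and their sets of free coordinates are nested by~\eqref{eq_key}. So these faces are nested.

The preimage $t^{-1}(0)$ is $E_1\cap\dots\cap E_n$. At each of its points the copies of the chart $[0,\infty)^n$ form a chart~$\R^n$ of~$Q$, in which $t_i$ has the same sign as~$x_i$. Hence $t$ is linearly homotopic to this chart without acquiring new zeros, and its local degree is the sign of the point. By~(i), $\deg t\ne0$.

Finally, there is a homeomorphism $h:[-1,1]^n\to\Delta^n$ taking each facet of the cube into a facet of the simplex: identify the cube with $[0,1]^n$ and shrink it along the rays from the origin onto $\{x_i\ge0,\ \sum x_i\le1\}$. Put $\pi=ht$, and label each facet of~$Q$ by the smallest face of~$\Delta^n$ containing the image under~$h$ of the corresponding face of the cube. This labelling is nested, and Theorem~\ref{theorem_nested} applies.
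\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_hyp}]
A chamber~$P$ of~$W$ is a compact simple polytope whose intersecting facets are orthogonal. By Poincar\'e's theorem \cite[Chapter~5, \S1]{ViSh93}, we have $W=W_P$ and $\RZ_P=\Lob^n/\ker(W\to\Z_2^m)$. Thus $\RZ_P$ and $\Lob^n/\Gamma$ have a common finite-sheeted covering, and it suffices to prove that $\RZ_P$ is URC.

The $n$ facets at any vertex of~$P$ form a good corner, since $\Lob^n$ does not contain $n+1$ pairwise orthogonal hyperplanes. The uniform lattice~$W$ does not contain~$\Z^2$, see \cite[III.$\Gamma$.3.10]{BrHa99}. By~\eqref{eq_Z2}, $P$ has no empty $4$-circuit. Now apply Theorem~\ref{theorem_corner}.
\end{proof}

\section{Proof of Theorem~\ref{theorem_cells}}
\label{section_cells}

Every nested labelling of~$P$ admits a mapping $\pi:P\to\Delta^n$ with $\pi(F_j)\subset\tau_j$. Namely, let the $k$th barycentric coordinate of~$\pi(y)$ be proportional to the distance from~$y$ to the union of those facets whose labels omit the $k$th vertex (take~$1$ if there are none). The labels of the facets through~$y$ form a chain and so have a common vertex; hence these distances are not all zero. In cases (a)--(d) we find a labelling for which $\pi|_{\partial P}$ has non-zero degree, and then use Theorem~\ref{theorem_nested}.

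\begin{proof}[Proof of \textup{(a)} and \textup{(b)}]
Given $\varphi:K\to(\partial\Delta^n)'$, let $\tau_j$ be the face with barycentre~$\varphi(v_j)$. This labelling is nested. A point $y\in F_j$ lies in a simplex of~$K$ containing~$v_j$, and the largest label of a vertex of this simplex contains both $\varphi(y)$ and~$\pi(y)$. So $\pi|_{\partial P}$ is linearly homotopic to~$\varphi$ in~$\partial\Delta^n$, which proves~(a).

For~(b), send the vertices of one $(n-1)$-simplex of~$L$ bijectively to $n$ vertices of~$\Delta^n$, and all other vertices of~$L$ to the remaining one. This gives a simplicial mapping $L\to\partial\Delta^n$ of degree~$\pm1$, whose barycentric subdivision satisfies~(a).
\end{proof}

\begin{proof}[Proof of \textup{(c)} and \textup{(d)}]
The constants come from the same computations as in \cite[Section~6]{Gai13}. In both cases there are a mapping $f:\partial P\to\bS^{n-1}$ of non-zero degree and points $\xi_j\in\bS^{n-1}$ such that
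\begin{equation}\label{eq_close}
\dist(f(y),\xi_j)<\varepsilon_n\ \text{ if }y\in F_j,\qquad
\dist(\xi_i,\xi_j)<\varepsilon_n\ \text{ if }F_i\cap F_j\ne\emptyset.
\end{equation}
In case~(c), take $\xi_j=f(v_j)$. In case~(d), let $f$ be the radial projection from the centre of the ball, and let $\xi_j$ be the direction of the perpendicular to the hyperplane of~$F_j$. Since $\sinh\rho_n=\cot(\varepsilon_n/2)$, the formula for the angle of parallelism gives $\dist(f(y),\xi_j)<\varepsilon_n/2$ for $y\in F_j$, and \eqref{eq_close} follows.

Regard $\bS^{n-1}$ as the unit sphere of the hyperplane $V=\{\sum x_k=0\}\subset\R^{n+1}$. For $x\in\bS^{n-1}$, arrange the coordinates of~$x$ in order, choose a largest gap~$g$ between consecutive ones, and let $\omega(x)$ be the set of indices of the coordinates above this gap. We have $g\ge1/R$, because
$$
n+1=\sum_{k<l}(x_k-x_l)^2\le g^2\sum_{k<l}(k-l)^2=(n+1)g^2R^2.
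$$
If $\omega(x)$ and~$\omega(x')$ are not nested, then $x_k-x_l\ge1/R$ and $x'_l-x'_k\ge1/R$ for some $k$ and~$l$. Hence $|x-x'|^2\ge2/R^2$, that is, $\dist(x,x')\ge\varepsilon_n$. By~\eqref{eq_close}, the faces~$\tau_j$ with vertex sets~$\omega(\xi_j)$ form a nested labelling.

Let $o$ be the barycentre of the standard simplex $\Delta^n\subset\R^{n+1}$, and suppose that $\pi(y)-o$ is a negative multiple of~$f(y)$ for some $y\in F_j$. For $k\notin\omega(\xi_j)$, the $k$th coordinate of~$\pi(y)$ is zero, so the $k$th coordinate of~$f(y)$ is maximal and $k\in\omega(f(y))$. Thus $\omega(\xi_j)$ and~$\omega(f(y))$ together contain all indices. This is impossible, since they are proper subsets and are nested by~\eqref{eq_close}. Therefore $\pi|_{\partial P}-o$ is linearly homotopic to~$f$ in $V\setminus\{0\}$, and $\deg\pi\ne0$.
\end{proof}

\begin{proof}[Proof of \textup{(e)} and \textup{(f)}]
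A flag complex of dimension $n-1$ has no $n+1$ pairwise adjacent vertices. So in case~(e) the facets at any vertex of~$P$ form a good corner, and Theorem~\ref{theorem_corner} applies.

We show that (f) implies~(e). Under~(f), the manifold~$\RZ_P$ is aspherical and its fundamental group does not contain~$\Z^2$, see \cite[II.4.1, III.$\Gamma$.3.10]{BrHa99}. Recall from \cite[Section~1.2]{Dav08} that $\RZ_P$ is homeomorphic to the set of $x\in[-1,1]^m$ for which the vertices~$v_j$ with $|x_j|<1$ span a simplex of~$K$, possibly empty. For a set~$I$ of vertices, replacing the coordinates outside~$I$ by~$1$ is a retraction of this set. If $K$ is not flag, take for~$I$ a minimal non-face with $|I|\ge3$; the retract is then the sphere~$S^{|I|-1}$. If $I$ is an empty $4$-circuit, the retract is $S^1\times S^1$. Neither can occur.
\end{proof}

\section{Proof of Theorem~\ref{theorem_all}}
\label{section_all}

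We use the following three results.

\begin{enumerate}
\item Charney and Davis \cite[Theorem~6.1, Corollary~6.2]{ChDa95}. For every~$n$ there is a hyperbolic manifold with corners~$P_0$ whose facets $D_1^{\pm},\ldots,D_n^{\pm}$ are totally geodesic and meet orthogonally, such that $D_i^+\cap D_i^-=\emptyset$ and $D_1^+\cap\dots\cap D_n^+$ is one point. It is obtained by cutting a closed arithmetic hyperbolic manifold~$M_0$ of simplest type along $n$ hypersurfaces, each of which is fixed pointwise by a non-trivial isometric involution of~$M_0$.

\item Haglund and Wise~\cite{HaWi12}, see also~\cite{BHW11}. Uniform arithmetic lattices of simplest type in $\Isom(\Lob^n)$ are virtually compact special.

\item Wise's Special Quotient Theorem \cite[Chapter~12]{Wis21}. If $G$ is a word-hyperbolic virtually compact special group and $\Lambda\subset G$ is a quasiconvex subgroup, then $\Lambda$ has a subgroup~$\Lambda'$ of finite index such that $G/\ncl{\Lambda'}$ is word-hyperbolic.
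\end{enumerate}

Quotients of this kind have already been used in connection with the Charney--Davis construction, for other purposes, by Lafont and Ruffoni~\cite{LaRu24} and by Bustamante, Reyes, and Riolo~\cite{BRR26}. We use one to remove empty $4$-circuits.

The universal covering of~$P_0$ is a convex right-angular polyhedron $\tP\subset\Lob^n$ with a locally finite family of facets, and $\Lambda=\pi_1(P_0)\subset\pi_1(M_0)$ acts on it cocompactly. Let $W$ be the group generated by the reflections in the facets of~$\tP$. By Poincar\'e's theorem, $\tP$ is a fundamental domain for~$W$, and the defining relations of~$W$ say that the generators are involutions and that generators of intersecting facets commute. The group~$\Lambda$ permutes the generators, and $G=W\rtimes\Lambda$ is a uniform lattice. Each generator of~$W$ is a lift of an isometry of~$M_0$. Hence $G$ lies in the normaliser of~$\pi_1(M_0)$ and is commensurable with~$\pi_1(M_0)$. By~(2), $G$ is virtually compact special. The subgroup~$\Lambda$ is quasiconvex, since it acts cocompactly on a convex set.

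Choose $\Lambda'$ as in~(3). Replacing it by $\Lambda\cap\ncl{\Lambda'}$, we may assume that it is normal in~$\Lambda$. Put $P=\tP/\Lambda'$. This is a finite-sheeted covering of~$P_0$, and we take as its facets the components of the preimages of the~$D_i^\pm$. They correspond to the $\Lambda'$-orbits of facets of~$\tP$, and two of them meet exactly when they have intersecting lifts. Killing $\Lambda'$ in $W\rtimes\Lambda$ identifies the generators of~$W$ within each $\Lambda'$-orbit, so
$$
G/\ncl{\Lambda'}\cong W_P\rtimes(\Lambda/\Lambda').
$$
This group is word-hyperbolic, and so does not contain~$\Z^2$. By~\eqref{eq_Z2}, $P$ has no empty $4$-circuit.

Let $E_1,\ldots,E_n$ be the facets of~$P$ through a preimage of the point $D_1^+\cap\dots\cap D_n^+$, with $E_i$ lying over~$D_i^+$. All points of $E_1\cap\dots\cap E_n$ project to that point, and so have the same sign. Any other facet lies over $D_i^+$ or~$D_i^-$ for some~$i$, and is then disjoint from~$E_i$. Thus $E_1,\ldots,E_n$ form a good corner, and $\RZ_P$ is URC by Theorem~\ref{theorem_corner}. It is a hyperbolic manifold, because the facets of~$P$ are totally geodesic and meet at right angles. \qed

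\end{document}
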